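\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[tm]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}

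\begin{document}
\title{How many curves have bounded height?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points of bounded height on Hilbert schemes and Chow varieties of positive-dimensional subvarieties, over any number field.

For every quasi-projective variety we prove an asymptotic formula for the number of its subvarieties of given positive dimension, given large degree, and bounded height. We also prove an asymptotic formula for the Hilbert scheme of smooth curves of degree $d$ and genus $g\ge C_nd^{3/2}$ in $\P^n$. We show that each of its components satisfies the Batyrev--Manin conjecture, for the Chow height and for the Grothendieck--Pl\"ucker embeddings of large degree.
\end{abstract}
\maketitle

\section{Introduction}

To count rational points on a Hilbert scheme is to count the subschemes of $\P^n$ defined over a number field $k$. Kass and Thorne \cite{KT} did this for pairs of points in the plane, using an explicit description of the Hilbert scheme. For curves and varieties of higher dimension no such description is available in general, and even the irreducible components have not been classified. We show that the rational points can nevertheless be counted.

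Heights are relative to $k$, so that $\P^N(k)$ has $\asymp B^{N+1}$ points of height at most $B$. A \emph{subvariety} is a geometrically integral closed subscheme $Z\subset\P^n_k$. If $X\subset \P^n_k$ is locally closed, we call $Z$ a subvariety of $X$ when its generic point lies in $X$. We use two kinds of height:
\begin{itemize}
\item $H(Z)$ is the height of the Chow form of $Z$;
\item $H_e(Z)$ is the height of the space of forms of degree $e$ vanishing on $Z$.
\end{itemize}
Over $\Q$, the second is the covolume of the lattice of integral forms vanishing on $Z$, as in \cite{KT}. For large $e$ it comes from a projective embedding of the Hilbert scheme.

Write $N_{X,p,d}(B)$ for the number of subvarieties of $X$ of dimension $p$ and degree $d$ with $H(Z)\le B$. Our first result makes no assumption on $X$.

\begin{tm}\label{thm:A}
Let $X\subset\P^n_k$ be locally closed and let $p\ge1$. There is a $d_0$ with the following property. If $d\ge d_0$ and $X$ has a subvariety of dimension $p$ and degree $d$, then
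\[
N_{X,p,d}(B)\sim cB^{a}\qquad(B\to\infty)
\]
for some $c>0$ and $a\in\Q$. The exponent satisfies
\[
a=\frac{(d/\delta)^{p+1}}{(p+1)!}+O_X(d^p),
\]
where $\delta$ is the least degree of a $(p+1)$-dimensional subvariety of $X$ whose normalization has a Weil divisor of degree $d$. This $\delta$ is a bounded periodic function of $d$. All but $o(B^a)$ of the subvarieties counted lie on $(p+1)$-dimensional subvarieties of $X$ of degree $\delta$.
\end{tm}

Theorem \ref{thm:master} gives $a$ and $c$ exactly. For example, curves of large even degree $d$ on a smooth quadric threefold have $a=(d+2)^2/8$.

Only the most numerous families contribute to Theorem \ref{thm:A}. Our second result treats components of the Hilbert scheme individually. Let $\cH_{d,g}$ be the Hilbert scheme of smooth geometrically connected curves of degree $d$ and genus $g$ in $\P^n_k$, where $n\ge3$.

\begin{tm}\label{thm:B}
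There is a constant $C_n$ such that the following holds when $g\ge C_nd^{3/2}$. Let $U\subset\cH_{d,g}$ be an open subscheme with $U(k)\neq\emptyset$. Let $H_*=H$, or let $H_*=H_e$ with $e$ sufficiently large in terms of $n,d,k$. Then
\[
\#\{Z\in U(k):H_*(Z)\le B\}\sim cB^a
\]
for some $c>0$ and $a\in\Q$.
\end{tm}

Smooth space curves of degree $d$ exist in every genus up to about $d^2/6$ \cite{GP}. The hypothesis therefore excludes only a proportion $O(d^{-1/2})$ of the genera that occur.

For a big line bundle $L$ on a smooth projective variety, let $\alpha(L)$ be the least $t$ for which $K+tL$ is pseudo-effective. Let $b(L)$ be the codimension of the smallest face of the pseudo-effective cone containing $K+\alpha(L)L$. For singular varieties one passes to a resolution. The \emph{Batyrev--Manin conjecture} \cite{BM} predicts $\sim cB^{\alpha(L)}(\log B)^{b(L)-1}$ points on a small enough open subset, over a large enough field.

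\begin{co}\label{cor:BM}
Let $g\ge C_nd^{3/2}$ and let $\cH$ be a geometrically irreducible component of $\cH_{d,g}$. There is a dense open $\cH^\circ\subset\cH$ such that, for $U\subset\cH^\circ$, the exponent in Theorem \ref{thm:B} is $\alpha(L_*)$, where $L_*$ is the line bundle giving $H_*$. Moreover $b(L_*)=1$. Thus $\cH$ satisfies the Batyrev--Manin conjecture for these heights.
\end{co}

\medskip
{\itshape Summary of the proof.}
We regard a $p$-dimensional subvariety as a divisor on a $(p+1)$-dimensional variety $Y$, and we sum over linear systems. A linear system with $h$ independent sections on a variety of degree $\delta$ has $\asymp B^{\sigma}$ members of height at most $B$, where $\sigma=h/\delta$. Two uniform estimates let us add these counts.

First, only $O(T^\kappa)$ linear systems are needed to account for all subvarieties of height at most $T$, where $\kappa\ll_n d^{(p+1)/2}$ (Proposition \ref{pr:systems}). Siegel's lemma bounds the number of $Y$. A Lefschetz theorem recovers the linear system from the intersection of one member with a linear space.

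Second, if $\sigma$ is large, a linear system that first appears at height $T$ contains $O(T^{\epsilon-\sigma/2}B^\sigma)$ subvarieties of height at most $B$ (Proposition \ref{pr:uniform}). Here we use that the Chow form of a member is a product of linear forms in the section defining it. This reduces the count to lattice points in a few convex bodies.

The sum converges once $\sigma$ exceeds a multiple of $\kappa$. For $p=0$ the Lefschetz step is unavailable, and we prove nothing here about Hilbert schemes of points.

\medskip
{\itshape Comparison to earlier work.}
Hypersurfaces in $\P^n$ are counted by Schanuel's theorem \cite{Scha}, and linear subspaces by results of Schmidt \cite{Sch68} and Thunder \cite{Th93}. Closed points of $\P^n$ have been counted in various ranges by Schmidt \cite{Sch95}, Masser and Vaaler \cite{MV}, Widmer \cite{Wi} and others. Le Rudulier \cite{LR}, Kass and Thorne \cite{KT}, and Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR} treat Hilbert schemes of two points on particular surfaces. We know of no earlier asymptotic formula for curves on an arbitrary variety, or for components of $\cH_{d,g}$ in this generality.

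As in \cite{KT}, our constant is a convergent sum over projective spaces, the shape predicted by Batyrev and Tschinkel \cite{BT}. Counting objects by their equations of small height is the method of Couveignes \cite{Cou} for number fields. Covering by convex bodies is the method of Thunder \cite{Th01} for decomposable form inequalities. The principle that curves of large genus lie on surfaces of small degree goes back to Halphen. For the related geometric problem of finding the dimension of a Chow variety, see \cite{EH,Leh}.

\section{Background on Chow varieties and linear systems}\label{sec:background}

\subsection{Definitions}
Fix $n>p\ge1$ and $d$, and put
\[
r=\big\lceil(2(p+2)!\,d)^{1/2}\big\rceil,\qquad \kappa=2n(r+1)^{p+1}+n(d+1).
\]
We assume throughout that $d>r$. Unless indicated otherwise, implied constants may depend on $k,n,d$ and $\epsilon$.

An effective $p$-cycle $D$ has a Chow form $\Ch_D(u)$, where $u=(u_0,\dots,u_p)$ is a tuple of linear forms. We write $H(D)$ for its height. See \cite[Chapter I]{Kol} for Chow varieties and their relative versions. For cycles of bounded degree we have $H(D_1+D_2)\asymp H(D_1)H(D_2)$. Intersecting properly with a fixed linear space, or projecting from a fixed linear space disjoint from $D$, specializes the Chow form. So it produces a cycle of height $\ll H(D)$.

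We will often need a general coordinate system or linear space for each member of a bounded family. By Noetherian induction it can be taken from one finite list of choices defined over $k$.

\begin{df}
Let $Y\subset\P^n$ be a subvariety of dimension $p+1$ and degree $\delta$, with normalization $\nu\colon Y'\to Y$. A \emph{system} $\Sigma$ consists of such a $Y$ and the linear equivalence class of an effective Weil divisor $D'$ on $Y'$ of degree $d$ with respect to $\nu^*\cO(1)$. We put
\[
V=H^0(Y',\cO(D')),\qquad h=\dim V,\qquad \sigma=\sigma(\Sigma)=h/\delta.
\]
The \emph{members} of $\Sigma$ are the cycles $D_f=\nu_*(D'+\dv f)$ for $f\in\P(V)$. A subvariety $Z$ \emph{belongs to} $\Sigma$ if it is a member and is not contained in $\operatorname{Sing}Y$. It then determines $f$.

A cycle on $Y$ is \emph{wide} if its support has degree greater than $r\delta$. The system is \emph{large} if $\sigma>2\kappa+2$.
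\end{df}

By B\'ezout's theorem, a form of degree at most $r$ that vanishes on a wide cycle vanishes on $Y$.

\begin{lm}\label{lm:h0}
An effective Weil divisor $D'$ of degree $d'$ on $Y'$ satisfies
\[
h^0(Y',\cO(D'))\le\delta\binom{\lfloor d'/\delta\rfloor+p+1}{p+1}.
\]
\end{lm}

\begin{proof}
Put $m=\lfloor d'/\delta\rfloor$. Cut $Y'$ successively by $p$ general hyperplanes. Each section is normal and irreducible, and the last is a smooth curve $\Gamma$. The restriction sequences give
\[
h^0(Y',\cO(D'))\le\sum_{j\ge0}\binom{j+p-1}{p-1}h^0\big(\Gamma,\cO(D')(-j)\big).
\]
The last factor vanishes for $j>m$. Otherwise it is at most $d'-j\delta+1\le\delta(m-j+1)$, and summing gives the result.
\end{proof}

\begin{lm}\label{lm:large}
Let $\Sigma$ be large.
\begin{enumerate}
\item[(a)] We have $d>r\delta$, and hence $\delta^2<d$ and $2\delta\le r$.
\item[(b)] A subvariety belonging to $\Sigma$ is wide and belongs to no other large system.
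\item[(c)] If $W\subset V$ has dimension at least $h/2$, then $D_f$ is wide for general $f\in W$.
\end{enumerate}
\end{lm}

\begin{proof}
We have $h/2>\delta\kappa\ge\delta\binom{r+p+1}{p+1}$, so (a) follows from Lemma \ref{lm:h0}. In particular a subvariety $Z$ belonging to $\Sigma$ is wide. If $Z$ belonged to large systems on $Y_1\ne Y_2$, it would be a component of $Y_1\cap Y_2$, giving $d\le\delta_1\delta_2<d$. On a given $Y$, the system is determined by $Z$. This proves (b).

For (c), the moving part of a general divisor in $\P(W)$ is reduced and has no component over $\operatorname{Sing}Y$. By Lemma \ref{lm:h0} its degree exceeds $r\delta$.
\end{proof}

\subsection{The height function on a system}

\begin{lm}\label{lm:norm}
There is a polynomial $F(f;u)$, homogeneous of degree $\delta$ in $f$, such that $F(f;\cdot)$ is a Chow form of $D_f$ for every nonzero $f\in V\otimes\bar k$. For each value of $u$, the form $F(\cdot\,;u)$ is a product of linear forms over $\bar k$.
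\end{lm}

\begin{proof}
Let $P_1,\dots,P_\delta$ be the points where the generic linear space $u=0$ meets $Y$, and put
\begin{equation}\label{eq:F}
F(f;u)=\Ch_{\nu_*D'}(u)\prod_{i=1}^\delta f(P_i).
\end{equation}
The product is the norm of $f$ along the proper, generically finite projection from $\{(y,u):y\in Y',\ u(\nu y)=0\}$ to the space of $u$. The divisor of a norm is the push-forward of the divisor. So $F(f;\cdot)$ has the same divisor as $\Ch_{D_f}$, and in particular it is a polynomial in $u$. Since this holds for all $f$, the function $F$ is a polynomial in $(f,u)$. It splits into linear forms for general $u$ by \eqref{eq:F}, and this is a closed condition.
\end{proof}

Fix values $u^{(1)},\dots,u^{(N)}$ over $k$ such that evaluation at them is a linear isomorphism on forms of multidegree $(d,\dots,d)$. Put $F_i=F(\cdot\,;u^{(i)})$. These forms have no common zero on $\P(V)$, and
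\begin{equation}\label{eq:HF}
H(D_f)\asymp H\big(F_1(f):\dots:F_N(f)\big).
\end{equation}
Given a basis of $V$, we write $H(F)$ for the height of the vector of all their coefficients.

\subsection{Weil's height machine}
We use two standard facts about a morphism $\psi$ of quasi-projective schemes. We always have $H(\psi(s))\ll H(s)^{O(1)}$. If $\psi$ is quasi-finite, then also
\begin{equation}\label{eq:qf}
H(s)\ll H(\psi(s))^{O(1)}.
\end{equation}
The second follows by Noetherian induction, because the pullback of an ample bundle by a generically finite map is big.

\begin{lm}\label{lm:basis}
Suppose that $\delta\le r^n$, that $H(Y)\le T$, and that $\Sigma$ has a member of height at most $T$. Then $V$ has a basis in which $H(F)\ll T^{O(1)}$.
\end{lm}

\begin{proof}
The normalization of the generic member of an irreducible family of varieties spreads out to a fiberwise normalization over a dense open set. So the $Y'$ form finitely many projective families over locally closed subsets of Chow varieties. Let $\cP$ be the relative Chow variety of effective divisors of degree $d$ in these families. It parametrizes the pairs $(Y,D')$, and the map $(Y,D')\mapsto(Y,\nu_*D')$ is quasi-finite. By \eqref{eq:qf}, the given member defines a point of $\cP(k)$ of height $\ll T^{O(1)}$.

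At the generic point of an irreducible closed subset of $\cP$, choose a basis of $V$ and form $F$. By generic flatness and base change, these specialize to a basis and its polynomial $F$ on a dense open subset. By Noetherian induction, $\cP$ is a finite union of locally closed sets on which the coefficients of $F$, in suitable bases, are regular functions. The lemma follows.
\end{proof}

\section{Lattices and the geometry of numbers}

\subsection{The number of systems}
Write the coordinates on $\P^n$ as $x_0,\dots,x_p,w,y_1,\dots,y_{n-p-1}$. We say they are \emph{adapted} to an effective $p$-cycle $D$ if $x\colon\supp D\to\P^p$ is a finite morphism that is \'etale over the $(r+1)^p$ \emph{grid points} $(1:i_1:\dots:i_p)$, $0\le i_j\le r$. General coordinates are adapted.

\begin{lm}\label{lm:grid}
In adapted coordinates, a form of degree $r$ vanishing on the fibers of $\supp D$ over the grid points vanishes on $\supp D$.
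\end{lm}

\begin{proof}
We use induction on the dimension, the case of dimension $0$ being clear. The sections of $\supp D$ by the hyperplanes $x_p=ix_0$, $0\le i\le r$, are generically reduced. By induction the form vanishes on them. On a component $Z$ they have total degree $(r+1)\deg Z$, so B\'ezout's theorem applies.
\end{proof}

\begin{lm}\label{lm:siegel}
There are sets $\cY(T)$ of $(p+1)$-dimensional subvarieties, increasing with $T\ge1$, with the following properties.
\begin{enumerate}
\item[(a)] The set $\cY(T)$ has $O(T^{2n(r+1)^{p+1}})$ elements, each of degree at most $r^n$ and height $\ll T^{O(1)}$.
\item[(b)] Every subvariety $Z$ of dimension $p$, degree $d$ and height at most $T$ belongs to a system on some $Y\in\cY(T)$.
\item[(c)] Every $Y$ carrying a wide effective $p$-cycle of degree $d$ and height at most $T$ is in $\cY(T)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $D$ have degree $d$ and height at most $T$, and take adapted coordinates from a finite list. For each $j$ we seek a form $G_j(x,w,y_j)$ of degree $r$ vanishing on $\supp D$. The number of unknown coefficients is
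\[
J=\binom{r+p+2}{p+2}\ge2d(r+1)^p.
\]
By Lemma \ref{lm:grid} it suffices to impose at most $d(r+1)^p\le J/2$ linear conditions. Each fiber is a zero-cycle of height $\ll T$. So the conditions span a subspace defined over $k$ of height $\ll T^{r(r+1)^p}$. Siegel's lemma \cite{BV} gives a nonzero solution with
\[
H(G_j)\ll T^{2r(r+1)^p/J}.
\]
Up to scalars there are $O(T^{2r(r+1)^p})$ forms satisfying this bound.

Define $\cY(T)$ to consist of the $(p+1)$-dimensional subvarieties that are irreducible components of $\{G_1=\dots=G_{n-p-1}=0\}$. Here the coordinates run over our list, and each $G_j$ is a form satisfying the bound or a nonzero iterated $y_j$-derivative of one. Then (a) follows from the geometric and arithmetic B\'ezout theorems \cite{BGS}.

For (b), we may also require that $(x,w)$ maps $Z$ onto a hypersurface of degree $d>r$. A nonzero form in $x,w,y_j$ of degree at most $r$ that vanishes on $Z$ must then involve $y_j$. After differentiating, we may assume that $G_j$ vanishes on $Z$ and $\partial G_j/\partial y_j$ does not. The differentials of the $G_j$ are now independent at the generic point of $Z$. So exactly one geometric component $Y$ of their zero locus contains $Z$. It is defined over $k$, has dimension $p+1$, and is smooth at that point.

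For (c), we may also require that $(x,w)$ maps $Y$ onto $\P^{p+1}$. The $G_j$ vanish on $Y$ because $D$ is wide. Their zero locus is finite over the generic point of $\P^{p+1}$, so $Y$ is one of its components.
\end{proof}

Call a linear space $\Lambda$ of codimension $p$ \emph{good} for $Y$ if $\Gamma=\nu^{-1}(\Lambda)$ is a smooth curve in the smooth locus of $Y'$. A general $\Lambda$ is good. Let $\widetilde Y\to Y'$ be a resolution that is an isomorphism over the smooth locus. By Kawamata--Viehweg vanishing, $H^j(\widetilde Y,\cO(-j))=0$ for $1\le j\le p$. The Koszul resolution of $\Gamma$ therefore shows that
\begin{equation}\label{eq:lef}
H^1(\widetilde Y,\cO)\longrightarrow H^1(\Gamma,\cO)\quad\text{is injective.}
\end{equation}

\begin{lm}\label{lm:classes}
Let $\deg Y\le r^n$, let $\Lambda$ be good for $Y$, and let $z$ be a zero-cycle. The effective divisors $D'$ of degree $d$ on $Y'$ for which $\nu_*D'$ meets $\Lambda$ properly in $z$ lie in $O(1)$ linear equivalence classes.
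\end{lm}

\begin{proof}
Linear equivalence may be tested over $\bar k$. The divisors in question form a constructible subset of $\cP$, varying in a bounded family with $(Y,\Lambda,z)$. So this subset has $O(1)$ irreducible components. It suffices to show that the class is constant along any smooth connected curve $A$ mapping to it.

The family over $A$ is a divisor on $Y'\times A$. Its strict transform on $\widetilde Y\times A$ defines a morphism $A\to\Pic(\widetilde Y)$. The restriction to $\Gamma\times A$ is supported on a finite set times $A$, so the composite $A\to\Pic(\Gamma)$ is constant. By \eqref{eq:lef}, the morphism $A\to\Pic(\widetilde Y)$ is constant too.
\end{proof}

\begin{df}
The \emph{size} $T(\Sigma)$ is the least $T\in\{2,4,8,\dots\}$ such that $Y\in\cY(T)$ and $\Sigma$ has a member of height at most $T$. It is infinite if there is no such $T$.
\end{df}

By Lemma \ref{lm:siegel}(c),
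\begin{equation}\label{eq:wide}
T(\Sigma)\le2H(D)\quad\text{for every wide member $D$ of $\Sigma$.}
\end{equation}

\begin{pr}\label{pr:systems}
There are $O(T^\kappa)$ systems of size at most $T$.
\end{pr}

\begin{proof}
Take a member $D$ of height at most $T$. From a finite list choose a good $\Lambda$ meeting $D$ properly, in a zero-cycle $z$. Also choose coordinates $X_0,\dots,X_n$ with $X_0\ne0$ on $z$. Up to $O(1)$ possibilities, $z$ is determined by its $n$ projections $(X_0:X_i)$ to $\P^1$. These are binary forms of degree $d$ and height $\ll T$, so there are $O(T^{n(d+1)})$ possibilities for $z$. Now apply Lemmas \ref{lm:siegel}(a) and \ref{lm:classes}.
\end{proof}

\subsection{The number of members of a system}
Put $\ell=[k:\Q]$, and normalize absolute values so that the product formula holds without multiplicities. Take an $\cO_k$-lattice in $k^h$ and a norm at each infinite place. They define a \emph{lattice height} $\widehat H(f)=\prod_v\|f\|_v$. Here $\|\cdot\|_v$ is the gauge of the completed lattice at a finite place, the norm at a real place, and its square at a complex place.

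For a lattice vector $f$, let $|f|$ be the maximum of its archimedean norms. Then $\widehat H(f)\le|f|^\ell$. By the finiteness of the class group and the unit theorem, every point of $\P^{h-1}(k)$ has a representative with $|f|^\ell\ll\widehat H(f)$. Let $\lambda_i$ be the least $\lambda$ such that the lattice has $i$ vectors, independent over $k$, with $|f|^\ell\le\lambda$. For $j>(i-1)\ell$, the $j$th successive minimum of the underlying $\Z$-lattice is at least $\lambda_i^{1/\ell}$. The usual upper bound for lattice points in a convex body gives
\begin{equation}\label{eq:gon}
\#\{f\in\P^{h-1}(k):\widehat H(f)\le R\}\ll\prod_{i=1}^h\max(1,R/\lambda_i),
\end{equation}
with a constant depending only on $h$ and $k$.

\begin{lm}\label{lm:bodies}
Let $F=(F_1,\dots,F_N)$ be forms of degree $\delta$ in $h$ variables over $k$. Suppose that they have no common zero and that each is a product of linear forms over $\bar k$. Then there is a set of $O(H(F)^\epsilon)$ lattice heights $\widehat H$ such that
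\[
H(F(f))\asymp\min_{\widehat H}\widehat H(f)^\delta\qquad(f\in\P^{h-1}(k)).
\]
The implied constants depend only on $k,h,\delta,N,\epsilon$.
\end{lm}

\begin{proof}
We use maximum norms on vectors and on coefficients. By Macaulay's theorem, the ideal of the $F_i$ contains all forms of degree $h\delta$. Solving for the coefficients by Cramer's rule gives numbers $0<c_v\le1$ with
\begin{equation}\label{eq:null}
|F(f)|_v\ge c_v|F|_v|f|_v^\delta,\qquad\prod_vc_v^{-1}\ll H(F)^{O(1)}.
\end{equation}
At finite places $c_v\in|k_v^\times|_v$, and $c_v=1$ for almost all $v$.

Fix $v$. Over an extension of $k_v$ of degree at most $\delta!$, write $F_i=a_i\prod_{j=1}^\delta L_{ij}$, where the $L_{ij}$ are linear forms with $|L_{ij}|_v=1$. For $f\in k_v^h$ with $|f|_v=1$, define the \emph{type} of $f$ to be the array
\[
t_{ij}=\max(c_v,|L_{ij}(f)|_v),
\]
with each entry rounded up to a power of $2$ if $v$ is infinite. There are $O((1+\log c_v^{-1})^{N\delta})$ types at an infinite place. At a finite place with residue field of order $q$, there are at most $(1+\log_qc_v^{-1})^{O(1)}$ types. By the divisor bound, there are $O(H(F)^\epsilon)$ ways to choose a type at every place.

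For a type $t$, let $\|\cdot\|_t$ be the norm with unit ball
\[
\{f:|f|_v\le1,\ |L_{ij}(f)|_v\le t_{ij}\text{ for all }i,j\},
\]
and put $b_t=\max_i|a_i|_v\prod_jt_{ij}$. Then $|F(f)|_v\le b_t\|f\|_t^\delta$ for all $f$.

Suppose that $f$ has type $t$, so that $\|f\|_t=1$. Consider the $i$th term in the definition of $b_t$. If $|L_{ij}(f)|_v\ge c_v$ for all $j$, this term is $\ll|F_i(f)|_v$. Otherwise it is $\ll c_v|F|_v\le|F(f)|_v$. Hence $b_t\ll|F(f)|_v$, with implied constant $1$ at finite places.

Each choice of types gives a lattice height $\prod_vb_t^{1/\delta}\|\cdot\|_t$, the constant being absorbed into an archimedean norm. These heights have the required property.
\end{proof}

\begin{pr}\label{pr:uniform}
Let $\Sigma$ have size $T<\infty$. The number of subvarieties of height at most $B$ belonging to $\Sigma$ is $O(T^\epsilon B^\sigma)$. If $\Sigma$ is large, it is $O(T^{\epsilon-\sigma/2}B^\sigma)$.
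\end{pr}

\begin{proof}
By \eqref{eq:HF} and Lemmas \ref{lm:basis} and \ref{lm:bodies}, there are $O(T^\epsilon)$ lattice heights with $H(D_f)\asymp\min\widehat H(f)^\delta$. Fix one. Since $H(D_f)\ge1$, all its minima satisfy $\lambda_i\gg1$. The first claim follows from \eqref{eq:gon} with $R\asymp B^{1/\delta}$.

Now let $\Sigma$ be large. By \eqref{eq:wide} we may assume that $T\le2B$. Let $i\ge h/2$, and take $i$ independent lattice vectors with $|f|^\ell\le\lambda_i$. The cycles whose support has degree at most $r\delta$ form a fixed closed subset of the Chow variety. By Lemma \ref{lm:large}(c), the linear combinations $f$ of our vectors for which $D_f$ is not wide lie on a hypersurface of bounded degree. So some combination with bounded integer coefficients gives a wide member. By \eqref{eq:wide},
\[
T\ll H(D_f)\ll\widehat H(f)^\delta\ll\lambda_i^\delta.
\]
Thus at least $h/2$ factors in \eqref{eq:gon} are $\ll(B/T)^{1/\delta}$, and the rest are $\ll B^{1/\delta}$.
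\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Let $\cZ$ be a set of subvarieties of dimension $p$ and degree $d$. We say that a system \emph{meets} $\cZ$ if some element of $\cZ$ belongs to it. We call $\cZ$ \emph{saturated} if, for every large system meeting it, $D_f\in\cZ$ for all $k$-points $f$ of a dense open subset of $\P(V)$.

The function $f\mapsto H(D_f)$ is a height attached to an adelic metric on $\cO(\delta)$. Schanuel's theorem holds for all adelic metrics \cite[Section 6]{Pey}. So there is a $c_\Sigma>0$ with
\begin{equation}\label{eq:schanuel}
\#\{f\in\P(V)(k):H(D_f)\le B\}\sim c_\Sigma B^\sigma.
\end{equation}
A proper closed subset of $\P(V)$ contributes $o(B^\sigma)$.

\begin{tm}\label{thm:master}
Let $\cZ$ be saturated, and let $a$ be the maximum of $\sigma(\Sigma)$ over the large systems meeting $\cZ$. If $a>3\kappa+3$, then
\[
\#\{Z\in\cZ:H(Z)\le B\}\sim\Big(\sum_\Sigma c_\Sigma\Big)B^a.
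\]
The sum is over the systems meeting $\cZ$ with $\sigma(\Sigma)=a$, and it converges.
\end{tm}

\begin{proof}
By Lemma \ref{lm:siegel}(b), each $Z$ counted belongs to a system of size at most $2B$. By Propositions \ref{pr:systems} and \ref{pr:uniform}, those belonging to no large system number $O(B^{3\kappa+3})$.

Each remaining $Z$ belongs to exactly one large system. After division by $B^a$, the contribution of a large system $\Sigma$ meeting $\cZ$ is $O(T(\Sigma)^{-\kappa-1/2})$, uniformly for $B\ge1$. This is summable by Proposition \ref{pr:systems}. By \eqref{eq:schanuel} and saturation, the contribution tends to $c_\Sigma$ if $\sigma(\Sigma)=a$, and to $0$ otherwise. The result follows by dominated convergence.
\end{proof}

\begin{rmk}
The exponent $3\kappa+3\ll_n d^{(p+1)/2}$ in this proof has the right order in $d$. Let $d=m^2$ and fix a smooth hypersurface of degree $m$ in $\P^{p+2}$. Its intersections with other hypersurfaces of degree $m$ belong to no large system, by Lemma \ref{lm:large}(a). They form a system with $\sigma\ge d^{(p+1)/2}/(p+2)!$.
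\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In this proof implied constants depend only on $X$. Let $\cZ$ be the set of subvarieties of $X$ of dimension $p$ and degree $d$. For large $d$, the closure $\overline X$ is cut out by forms of degree at most $r$. If a large system meets $\cZ$, then $Y\subset\overline X$ by Lemma \ref{lm:large}(b). Having an absolutely irreducible Chow form is an open condition on $f$, and so is not lying in $\overline X\setminus X$. Hence $\cZ$ is saturated.

We next show that $\delta$ is bounded. Partition $X$ into finitely many smooth irreducible locally closed strata. Apart from finitely many exceptions, a $p$-dimensional subvariety has its generic point in a stratum $X_1$ of dimension greater than $p$, which is then geometrically irreducible. Among the $p$-dimensional subvarieties of $X_1$, choose $Z_1,\dots,Z_j$ whose degrees have the same greatest common divisor as all of them. Cut $\overline{X_1}$ by general hypersurfaces of high degree containing the $Z_i$. By Bertini's theorem we obtain a subvariety $Y$ of dimension $p+1$ that contains each $Z_i$ and is smooth at its generic point. The degree of every $p$-dimensional subvariety of $X_1$ is then the degree of a Weil divisor on $Y'$.

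Thus $\delta\le\delta_0$ for a constant $\delta_0$. The degrees of Weil divisors on any $Y'$ form a group containing $\deg Y$, so $\delta$ depends only on $d$ modulo $\delta_0!$.

For each residue class that occurs, fix a $Y$ of degree $\delta$ and a Weil divisor $D_0$ on $Y'$ with degree in that class. Write $d=\deg D_0+m\delta$. For large $m$ the sheaf $\cO(D_0)(m)$ is very ample on the smooth locus of $Y'$. It has
\[
\frac{\delta m^{p+1}}{(p+1)!}+O(m^p)
\]
independent sections, and by Bertini's theorem a general one gives an element of $\cZ$. This proves the lower bound for $a$. Lemma \ref{lm:h0} gives the upper bound. It also shows that, for large $d$, no $Y$ of degree greater than $\delta$ carries a system with $\sigma=a$.

Finally $a>3\kappa+3$ for large $d$, so Theorem \ref{thm:master} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:curves}

From now on $p=1$, so that $r\ll_n d^{1/2}$ and $\kappa\ll_n d$.

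\subsection{The Chow height}

\begin{lm}\label{lm:genus}
If $C_n$ is large enough and $g\ge C_nd^{3/2}$, then every $Z\in\cH_{d,g}(k)$ belongs to a system with $\sigma>3\kappa+3$. Near $Z$, the map $f\mapsto D_f$ is a morphism to $\cH_{d,g}$.
\end{lm}

\begin{proof}
Since $g<d^2$, we have $d>C_n^2$, and so $d>r$. Take $Y$ and $G_1,\dots,G_{n-2}$ as in the proof of Lemma \ref{lm:siegel}(b), and put $s=\sum\deg G_j-n-1\le nr$. The map from the Koszul complex of the $G_j$ to $\cO_Y$ induces
\[
\omega_Y=\mathcal{E}xt^{n-2}(\cO_Y,\omega_{\P^n})\longrightarrow\cO_Y(s).
\]
This is an isomorphism at the generic point of $Z$. Composing with the trace $\nu_*\omega_{Y'}\to\omega_Y$, we find that $\cO(s)-K_{Y'}$ is the class of an effective divisor not containing $Z$. The same holds on the minimal resolution $\widetilde Y$, by the negativity lemma, because $K_{\widetilde Y}$ is nef over $Y'$. The strict transform of $Z$ is isomorphic to $Z$, and we denote it by $Z$ also. We have shown that $K_{\widetilde Y}\cdot Z\le nrd$.

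By adjunction $Z^2\ge2g-2-nrd\ge g$. The Hodge index theorem gives $\delta\le d^2/g\le d^{1/2}$. By \eqref{eq:lef} we have $h^1(\widetilde Y,\cO)\le\delta^2\le d$. Riemann--Roch for the normal bundle of $Z$ now gives
\[
h\ge h^0(\widetilde Y,\cO(Z))\ge g-K_{\widetilde Y}\cdot Z-h^1(\widetilde Y,\cO)\ge g/2.
\]
Therefore $\sigma\ge g^2/(2d^2)\ge C_n^2d/2>3\kappa+3$.

The maps $\cO(-Z)\to\cO_{Y'}$ given by $f\in\P(V)$ are all injective, so their cokernels define a flat family of curves on $Y'$. The fiber $Z$ is smooth, geometrically connected and embedded by $\nu$. These are open conditions.
\end{proof}

It follows that $U(k)$ is saturated for every open $U\subset\cH_{d,g}$. Theorem \ref{thm:master} then proves Theorem \ref{thm:B} for $H_*=H$.

\subsection{The heights $H_e$}
The map from $\P(V)$ to the Hilbert scheme may have points of indeterminacy. We control their effect with a form of Ekedahl's sieve \cite{Eke}.

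\begin{lm}\label{lm:sieve}
Let $\Phi$ be a tuple of forms of degree $m$ in $h$ variables with no common factor. For $\Delta\ge1$,
\[
\#\{f\in\P^{h-1}(k):H(f)\le R,\ \Phi(f)\ne0,\ H(\Phi(f))\le H(f)^m/\Delta\}\ll H(\Phi)^{O(1)}R^h\Delta^{-\eta}.
\]
Here $\eta>0$ and the implied constants depend only on $k,h,m$ and the number of forms.
\end{lm}

\begin{proof}
We may assume that $m\ge1$ and $\Delta\le R^m$, so any power saving in $R$ is acceptable. In this proof we suppress factors $H(\Phi)^{O(1)}$.

Scale $\Phi$ to have integral coefficients of size $\ll1$ in this sense. Choose coprime forms $P,P'$ that are bounded integer combinations of its entries. After a bounded change of variables, the coefficient $a$ of $f_h^m$ in $P$ is nonzero. The resultant $Q$ of $P,P'$ with respect to $f_h$ is nonzero, lies in the ideal $(P,P')$, and does not involve $f_h$.

Put $A=R^{1/\ell}$. Represent each point by $f\in\cO_k^h$ with all conjugates $O(A)$, and let $\fd$ be the ideal generated by $\Phi(f)$. Suppose that $|P(f)|<A^m\Delta^{-1/(2\ell)}$ in some embedding. Given the other coordinates, $f_h$ then lies within $O(A\Delta^{-1/(2\ell m)})$ of one of $m$ roots in that embedding. This contributes $O(R^h(\Delta^{-1/(2\ell m)}+A^{-1}))$. The points with $Q(f)=0$ contribute $O(R^{h-1})$. For all remaining points we have $N\fd\ge\Delta^{1/2}$.

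By factoring $P$ in $f_h$, we see that $\fp^j\mid P(f)$ confines $f_h$ to at most $m$ classes modulo $\fp^{\lceil(j-\operatorname{ord}_\fp a)/m\rceil}$ whenever $j\ge\operatorname{ord}_\fp a$.

Suppose that $N\fd>A$. Given the other coordinates, the condition $\fd\mid Q(f)$ leaves $O(R^\epsilon)$ choices for $\fd$. For each there are $O(R^{1+\epsilon}A^{-1/m})$ choices for $f_h$, which is acceptable.

An ideal with $N\fd\le A$ contributes $O(R^h\rho(\fd))$, where $\rho(\fd)$ is the density of solutions of $P\equiv Q\equiv0\pmod\fd$. This function is multiplicative, and $\rho(\fp^j)\le mN\fp^{-(j-\operatorname{ord}_\fp a)/m}$. Also $\rho(\fp^j)\le\rho(\fp)\le m^3N\fp^{-2}$ unless $\fp$ divides $a$ or the content of $Q$. Hence $\sum_\fd\rho(\fd)N\fd^{1/(4m)}\ll1$. So the ideals with $\Delta^{1/2}\le N\fd\le A$ contribute $O(R^h\Delta^{-1/(8m)})$.
\end{proof}

Let $L$ and $L_e$ be the line bundles giving $H$ and $H_e$, and fix a large $e_0$. By Knudsen and Mumford \cite{KM}, $L_e$ is a quadratic polynomial in $e\ge e_0$ with second difference $L$. That is,
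\begin{equation}\label{eq:KM}
L_e=\binom j2L+jL_{e_0+1}-(j-1)L_{e_0},\qquad j=e-e_0.
\end{equation}

Let $\Sigma$ be a large system meeting $\cH_{d,g}(k)$, of size $T$. The Pl\"ucker coordinates of the degree $e$ part of the ideal of $D_f$ are given by a tuple $\Phi_e(f)$ of forms with no common factor. Let $m_e$ be their degree. By Lemma \ref{lm:genus} we have $\Phi_e(f)\ne0$ when $D_f\in\cH_{d,g}$ belongs to $\Sigma$. Restricting \eqref{eq:KM} to a general line of $\P(V)$ gives
\[
m_e=\delta\binom j2+jm_{e_0+1}-(j-1)m_{e_0}.
\]
We may spread out $\Phi_{e_0}$ and $\Phi_{e_0+1}$ together with $F$ in the proof of Lemma \ref{lm:basis}. This shows that they have bounded degree, and height $T^{O(1)}$ in a basis for which $H(F)=T^{O(1)}$. In particular $h/m_e$ takes finitely many values for each $e$.

Put
\[
\gamma(f)=\max\Big(1,\ \max_{i\in\{e_0,e_0+1\}}\frac{H(f)^{m_i}}{H(\Phi_i(f))}\Big).
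\]
For $Z=D_f$ we have $H(Z)=H(f)^\delta T^{O(1)}$ by \eqref{eq:null}. Hence $H_i(Z)=H(Z)^{m_i/\delta}(T\gamma(f))^{O(1)}$ for $i=e_0,e_0+1$. By \eqref{eq:KM}, the conditions $H_e(Z)\le B$ and $\Delta\le\gamma(f)<2\Delta$ imply that
\[
H(Z)\ll_eB':=B^{\delta/m_e}(T\Delta)^\theta,\qquad\text{where }\theta=O(1/e).
\]
Proposition \ref{pr:uniform} bounds the number of such $Z$ by $O_e(B'^\sigma T^{-\kappa-3/4})$. Lemma \ref{lm:sieve} bounds it by $O_e(B'^\sigma T^{O(1)}\Delta^{-\eta})$, with exponents independent of $e$. A weighted geometric mean of the two bounds is $O_e(B'^\sigma T^{-\kappa-1/2}\Delta^{-2\eta'})$, with $\eta'>0$ independent of $e$. Take $e$ so large that $\theta\sigma\le\min(1/4,\eta')$ for all $\Sigma$, and sum over dyadic ranges. We obtain
\begin{equation}\label{eq:He}
\#\{Z=D_f\in\cH_{d,g}(k)\text{ belonging to }\Sigma:H_e(Z)\le B,\ \gamma(f)\ge\Delta\}\ll_eB^{h/m_e}T^{-\kappa-1/4}\Delta^{-\eta'}.
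\end{equation}

It remains to prove an asymptotic formula on one system $\Sigma$ meeting $U(k)$. Write
\[
H_e(D_f)=H(f)^{m_e}\prod_v\rho_v(f),\qquad\rho_v(f)=\|\Phi_e(f)\|_v/|f|_v^{m_e},
\]
with the norms used to define $H_e$. For large $J$, replace $\rho_v$ by $\max(\rho_v,1/J)$ at the infinite places and the places of norm at most $J$, and by $1$ elsewhere. This defines a height $H^{(J)}\ge H_e$ attached to an adelic metric on $\cO(m_e)$. Its counting function is $\sim c_JB^{h/m_e}$, where $c_J$ is positive and nondecreasing. By \eqref{eq:He}, the $c_J$ are bounded.

If $H^{(J)}(f)\ne H_e(D_f)$, then $\prod_v\rho_v(f)\ll_{\Sigma,e}1/J$. We count such $f$ with $H_e(D_f)\le B$. Those with $\gamma(f)\ge\Delta$ are bounded by \eqref{eq:He}. The others have $H(f)\ll_{\Sigma,e,\Delta}B^{1/m_e}$. By Lemma \ref{lm:sieve} applied to $\Phi_e$, they number $O_{\Sigma,e,\Delta}(B^{h/m_e}J^{-\eta_e})$ for some $\eta_e>0$. Let $B$, $J$ and $\Delta$ tend to infinity in that order. We find that $\Sigma$ contributes $\sim(\lim c_J)B^{h/m_e}$.

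Finally we sum over $\Sigma$ by dominated convergence, using Proposition \ref{pr:systems} and \eqref{eq:He} with $\Delta=1$. This proves Theorem \ref{thm:B}, with $a$ the maximum of $h/m_e$ over the large systems meeting $U(k)$. \qed

\section{The Batyrev--Manin conjecture}

We now prove Corollary \ref{cor:BM}. Let $\cH^\circ\subset\cH$ be a dense open set, disjoint from the other components, on which $h$, $\delta$, $m_{e_0}$ and $m_{e_0+1}$ take their generic values. For $U\subset\cH^\circ$, the exponent in Theorem \ref{thm:B} is $\sigma=h/\delta$ or $h/m_e$. What remains is geometric, and we work over $\C$. Lemmas \ref{lm:h0}, \ref{lm:large}, \ref{lm:norm}, \ref{lm:grid} and \ref{lm:genus} hold over any field of characteristic zero, since the forms $G_j$ exist by linear algebra.

A general curve of $\cH$ belongs to a unique large system, whose general member lies in $\cH$. Send the curve to the image of its system in the Chow variety. This is a rational map whose general fibers are these images, and each image has normalization $\P(V)$. Normalizing the family of images and resolving, we obtain a morphism
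\[
\varphi\colon M\longrightarrow S
\]
of smooth projective varieties. Here $M$ is birational to $\cH$, and $\varphi$ is smooth with fibers $\P^{h-1}$ over a dense open set $S^\circ$. We may assume that distinct points of $S^\circ$ give distinct systems. We may also assume that the maps from $M$ and $S$ to the Chow varieties of curves and of surfaces are morphisms. Then $L$ is big and nef on $M$. Fix an ample divisor $A$ on $S$.

\begin{pr}\label{pr:pseff}
For small $\varepsilon>0$, the class $K_M+\sigma L-\varepsilon\varphi^*A$ is pseudo-effective.
\end{pr}

\begin{proof}
Suppose not. For small rational $\varepsilon$, the class $\sigma L-\varepsilon\varphi^*A$ is that of a big klt boundary. By \cite[Corollary 1.3.3]{BCHM}, the minimal model program for this pair ends in a Mori fiber space. A general complete intersection curve in a general fiber lifts to a smooth curve $C\subset M$ with
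\begin{equation}\label{eq:neg}
(K_M+\sigma L)\cdot C<\varepsilon\,\varphi^*A\cdot C.
\end{equation}
These curves cover $M$, and $C$ can be chosen to avoid any given closed subset of codimension two.

The generic point of $C$ gives a curve $Z$ over $K=\C(C)$, with its surface $Y$ and its space $V=H^0(Y',\cO(Z))$. Write $\hgt$ for logarithmic heights over $\overline K$, normalized relative to $K$, and put $\beta=\hgt(Z)=L\cdot C$. Let $\cF\subset T_M$ be the kernel of $d\varphi$. It is a subbundle near $C$, and
\begin{equation}\label{eq:split}
-K_M\cdot C\le\deg\cF|_C-\varphi^*K_S\cdot C.
\end{equation}
We bound the two terms by analogues of Propositions \ref{pr:systems} and \ref{pr:uniform}.

\smallskip
\emph{Step 1: the base.} We claim that every wide member $D$ over $\overline K$ satisfies
\begin{equation}\label{eq:base}
-\varphi^*K_S\cdot C\le\kappa\hgt(D),\qquad\varphi^*A\cdot C\ll\hgt(D),
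\end{equation}
with an implied constant independent of $C$ and $\varepsilon$.

A general constant projection to $\P^3$ takes $Y$ to a surface whose equation $G$ has degree $\delta$ and height $\hgt(Y)$. The forms of degree $r$ on $\P^3$ vanishing on the image of $\supp D$ are exactly the multiples of $G$. Compute the height of this space by Gauss's lemma, and bound it using Lemma \ref{lm:grid}. This gives
\begin{equation}\label{eq:htY}
\binom{r-\delta+3}3\hgt(Y)\le r(r+1)\hgt(D).
\end{equation}
The map sending a point of $\varphi^{-1}(S^\circ)$ to its pair $(Y,D)$ is quasi-finite. So the second inequality in \eqref{eq:base} follows from \eqref{eq:htY} and the function field form of \eqref{eq:qf}.

Let $t$ be the dimension of the image of $S$ in the Chow variety of surfaces. A surface is determined up to finitely many choices by $n-2$ projections to $\P^3$, so $t+1\le n\binom{\delta+3}3$. A finite linear projection of the image gives a surjective morphism $\psi\colon S\to\P^t$.

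A component of a general fiber of $\psi$ parametrizes distinct divisor classes on one surface $Y'$. Taking the class of the strict transform of a general member defines a generically injective rational map from it to $\Pic(\widetilde Y)$. So the component is not uniruled. By Campana and P\u aun \cite{CP}, a foliation with algebraic, non-uniruled general leaves has pseudo-effective canonical class. Hence $K_S+(t+1)\psi^*\cO(1)$ is pseudo-effective, and
\[
-\varphi^*K_S\cdot C\le n\binom{\delta+3}3\hgt(Y).
\]
Since $r\ge2\delta$, the first inequality in \eqref{eq:base} now follows from \eqref{eq:htY}.

\smallskip
\emph{Step 2: the fibers.} Use the notation of \eqref{eq:F} with $D'=Z$. At each point of $C$, consider the $f\in V$ for which all $f(P_i)$ are integral over the Gauss valuation ring of $K(u)$. Equivalently, for an indeterminate $\tau$, the coefficients of $F(\tau+f;u)$ lie in the fractional ideal generated by those of $\Ch_Z$. These $f$ form a module over the local ring. Because the coefficients of $F$ have no common zero on $\P(V)$, this module is a lattice, and it is spanned by a fixed basis of $V$ at almost all points. The lattices define a vector bundle $\cV$ on $C$, in which $1$ spans a trivial subbundle.

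At the generic point of $C$ we have $\cF=V/K\cdot1$, where $f$ corresponds to the first-order deformation $Z+\dv(1+\epsilon f)$. We claim that
\[
\cF|_C\subset\cV/\cO_C.
\]
Over $S^\circ$ this is clear from Lemma \ref{lm:norm}, since $M$ is \'etale-locally a projective bundle.

Let $E\subset M$ be a prime divisor over $S\setminus S^\circ$, and let $\xi$ be a section of $\cF$ at its generic point. The derivation $\xi$ kills a nonzero function vanishing on $E$, pulled back from $S$. Hence it is tangent to $E$. Extend $\xi$ to the algebraic closure of $\C(M)(u)$, with $\xi(u)=0$. Ramification is tame in characteristic zero, so $\xi(y)/y$ is integral over the Gauss valuation ring of $E$ for every nonzero $y$.

Write the generic member as $Z_0+\dv s$, where $Z_0$ is a member defined over $\overline{\C(S)}$. Then $\xi$ corresponds to $f=\xi(s)/s$. The points $P_i$ are algebraic over $\C(S)(u)$, so $f(P_i)=\xi(s(P_i))/s(P_i)$ is integral. The conjugates of $f$ over $\C(M)$ differ by constants, and averaging them gives a representative over $\C(M)$ with the same property. Since $C$ meets each $E$ only at general points, the claim follows. In particular,
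\begin{equation}\label{eq:fiber}
\deg\cF|_C\le\deg\cV.
\end{equation}

\smallskip
\emph{Step 3: slopes.} Let $\mu_1\ge\dots\ge\mu_h$ be the Harder--Narasimhan slopes of $\cV$. Let $\cW$ be a step of the filtration, with least slope $\mu$, and let $\mu'<\mu$. The largest slope of $\operatorname{Sym}^m\cW^\vee$ is $-m\mu$. So on the bundle of lines in $\cW$, the class of $\cO(1)$ plus $\mu'$ fibers is not pseudo-effective. By \cite{BDPP} it is negative on a covering family of curves.

Such a curve gives a line subbundle of $\cW$ on a finite cover of $C$, of normalized degree greater than $\mu'$. The polynomial $F$ maps the $\delta$th power of this subbundle nontrivially to a sum of copies of $L$. So the corresponding member satisfies $\hgt(D)\le\beta-\delta\mu'$.

Heights are nonnegative, so $\mu_1\le\beta/\delta$. Put $\beta'=\beta-\delta\mu_{\lceil h/2\rceil}\ge0$. Then
\[
\deg\cV=\sum\mu_i\le\sigma\beta-\sigma\beta'/2.
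\]
The step with least slope $\mu_{\lceil h/2\rceil}$ has rank at least $h/2$, so its general member is wide by Lemma \ref{lm:large}(c). Therefore \eqref{eq:base} holds with $\beta'$ in place of $\hgt(D)$. Combining this with \eqref{eq:split} and \eqref{eq:fiber} gives
\[
(K_M+\sigma L)\cdot C\ge(\sigma/2-\kappa)\beta'\ge\beta'\gg\varphi^*A\cdot C.
\]
For small $\varepsilon$ this contradicts \eqref{eq:neg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BM}]
Let $\widetilde M\to M$ be a smooth projective modification on which the map to the Hilbert scheme is a morphism, with reduced exceptional divisor $E$. Let $R$ be a general line in a general fiber of $\varphi$. These lines cover $\widetilde M$, and
\[
K_{\widetilde M}\cdot R=-h,\qquad L\cdot R=\delta,\qquad L_e\cdot R=m_e.
\]
Thus $\alpha(L)\ge\sigma$ and $\alpha(L_e)\ge h/m_e$.

The hyperplane $R^\perp\subset N^1(\widetilde M)_{\mathbb R}$ is spanned by the components of $E$ and the prime divisors that do not dominate $S$. Subtracting any one of these from a large multiple of $\varphi^*A+E$ leaves an effective class. So the pseudo-effective classes in $R^\perp$ form a face of codimension one, with $\varphi^*A+E$ in its relative interior.

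The components of $E$ have positive discrepancy. By Proposition \ref{pr:pseff}, the class $K_{\widetilde M}+\sigma L$ therefore lies in the relative interior of this face. By \eqref{eq:KM}, the classes $K_{\widetilde M}+(h/m_e)L_e\in R^\perp$ converge to it as $e\to\infty$. So they too lie in the relative interior for large $e$. Hence $\alpha(L)=\sigma$, $\alpha(L_e)=h/m_e$, and $b(L)=b(L_e)=1$. The same holds over $k$, on passing to Galois-invariant classes.
\end{proof}

\end{document}
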